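\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defn}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bbH}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Integrals of the Ricci curvature]{Bounding hyperbolic volume and eigenvalues by integrals of the Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the hyperbolic metric of a closed hyperbolic manifold of dimension $m\ge4$ minimizes $\int|\Rm|^{m/2}$ and $\int|\Ric|^{m/2}$ among all Riemannian metrics, uniquely up to scaling and diffeomorphism. The second integral also bounds the simplicial volume of any closed oriented manifold. For the spectrum, less integrability is needed: each eigenvalue of the Laplace-Beltrami operator is bounded by a multiple of its Weyl term plus a multiple of the mean value of the negative part of the Ricci curvature. In this last estimate the $L^1$ norm cannot be replaced by an $L^p$ norm with $p<1$.
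\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $m\ge2$ and volume $V$, with Laplace eigenvalues $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$. We write $\Ric^-\ge0$ for the negative part of the Ricci tensor and set
$$r_-=m^{-1/2}\,|\Ric^-|,$$
all tensor norms being Hilbert-Schmidt norms. Thus $r_-=m-1$ for a hyperbolic metric, and $r_-\le m-1$ whenever $\Ric\ge-(m-1)g$. We are interested in lower bounds for the functionals
$$g\mapsto \int_M r_-^{\,p}\,dv,\qquad g\mapsto\int_M|\Ric|^{p}\,dv,\qquad g\mapsto\int_M|\Rm|^{p}\,dv,$$
which are scale invariant when $p=m/2$.

Minimizing $\int|\Rm|^{m/2}$ is a classical way to look for a best metric on a manifold; see Berger \cite[Chapter 11]{Be} and LeBrun \cite{Le}. Hyperbolic metrics are the basic test case. They are minimizers in dimensions 2 and 4 by the Gauss-Bonnet formula, and in dimension 3 by the work of Perelman (see \cite[\S93]{KL}). In all dimensions they are local minimizers, by a theorem of Besson, Courtois and Gallot \cite{BCG1}.

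Under the pointwise hypothesis $\Ric\ge-(m-1)g$ much more is known. Gromov \cite{G1} bounded the simplicial volume $\|M\|$ by a multiple of $V$. Besson, Courtois and Gallot \cite{BCG2} proved that $V\ge|\deg f|\Vol(X)$ for any map $f$ to a closed hyperbolic $m$-manifold $X$, $m\ge 3$, and that equality forces $f$ to be homotopic to a Riemannian covering. Following Cheng \cite{Ch}, Buser \cite{Bu} showed that $\lambda_k\le C(m)(1+(k/V)^{2/m})$.

These three results rest on volume comparison. Gallot \cite{Ga}, Petersen and Wei \cite{PW}, and Petersen and Sprouse \cite{PS} developed comparison theory, with applications to simplicial volume and to eigenvalues, under $L^p$ bounds on $r_-$ with $p>m/2$. For $p\le m/2$ volume comparison is false. The scale-invariant exponent is therefore out of reach of this method.\\

\noindent\emph{Do the bounds on hyperbolic volume, simplicial volume and eigenvalues remain true at the exponent $m/2$? In particular, do hyperbolic metrics minimize $\int|\Rm|^{m/2}$ in every dimension?}\\

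We answer both questions affirmatively. Our first estimate has the optimal constant.

\begin{thm}\label{hyp}
Let $M$ and $X$ be closed connected oriented manifolds of dimension $m\ge4$, with $X$ hyperbolic, and let $f:M\to X$ have nonzero degree. For every metric $g$ on $M$,
$$\int_M r_-^{\,m/2}\,dv\ \ge\ (m-1)^{m/2}\,|\deg f|\,\Vol(X).$$
Equality holds if and only if, after rescaling $g$, the map $f$ is homotopic to a Riemannian covering.
\end{thm}

We have $|\Rm|^2\ge\frac2{m-1}|\Ric|^2\ge\frac{2m}{m-1}r_-^2$, with equalities for hyperbolic metrics. Taking for $f$ the identity gives

\begin{cor}\label{optimal}
On a closed oriented hyperbolic manifold of dimension $m\ge4$, the hyperbolic metric minimizes $\int|\Rm|^{m/2}$ and $\int|\Ric|^{m/2}$. For each functional it is the only minimizer up to scaling and diffeomorphism.
\end{cor}

\noindent To our knowledge this is new for $\Rm$ when $m\ge5$, and for $\Ric$ when $m\ge4$. The same estimate applies to the simplicial volume.

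\begin{thm}\label{simp}
Every closed oriented Riemannian manifold of dimension $m\ge4$ satisfies
$$\|M\|\le\sqrt{m!}\int_M r_-^{\,m/2}\,dv .$$
\end{thm}

Schoen \cite{S} and Gromov \cite{G2} conjectured stronger inequalities of these two types, involving only the scalar curvature. We do not prove those here.

For eigenvalues, one can go far below the exponent $m/2$.

\begin{thm}\label{eig}
For every closed connected Riemannian manifold of dimension $m\ge2$ and every $k\ge1$,
$$\lambda_k\le C(m)\left(\frac1V\int_M r_-\,dv+\Big(\frac kV\Big)^{2/m}\right).$$
In particular, $\lambda_kV^{2/m}\le C(m)\big(\|r_-\|_{L^{m/2}}+k^{2/m}\big)$.
\end{thm}

The term containing $k$ has the order of the Weyl law and involves no curvature. Some curvature term is necessary, by the examples of Colbois and Dodziuk \cite{CD}. We make no attempt to optimize $C(m)$. The Gauss equation gives $r_-\le C(m)|\mathrm{II}|^2$ for a Euclidean submanifold with second fundamental form $\mathrm{II}$, whence

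\begin{cor}
A closed connected $m$-dimensional submanifold of a Euclidean space of any dimension satisfies, for all $k\ge1$,
$$\lambda_k\le C(m)\left(\frac1V\int_M|\mathrm{II}|^2\,dv+\Big(\frac kV\Big)^{2/m}\right).$$
\end{cor}

Volume comparison is also avoided by Colbois, Dryden and El Soufi \cite{CDE}. They study a submanifold of arbitrary codimension through its projections. By counting multiplicities and averaging over the projections, they bound the volume of small pieces, and this bound replaces the Bishop-Gromov inequality. We work with maps into spaces of densities. For Theorems \ref{hyp} and \ref{simp} we use the constructions of \cite{BCG2,G1}, and the new step is the sharp Proposition \ref{fisher}. For Theorem \ref{eig}, averaging over random projections transfers an estimate for one real function to a whole family of sets. The part of the intersection index of \cite{CDE} is played by the following multiplicity.

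\begin{defn}
Let $\nu$ be a finite measure on the parameter space of a jointly measurable family of sets $E\subset M$. Its \emph{multiplicity} is the function $x\mapsto\int\one_E(x)\,d\nu$. We call $\nu$ a \emph{packing} if the multiplicity is at most $1$, and a \emph{cover} if it is identically $1$.
\end{defn}

Let $P_t=e^{t\Delta}$ be the heat semigroup, where $\Delta=\dv\nabla$, and let $|E|$ be the volume of $E$. Theorem \ref{eig} is a consequence of the next statement, which fills half of $M$ with small sets that retain heat.

\begin{thm}\label{pack}
There is $c=c(m)\in(0,1)$ with the following property. If $t>0$ and $\frac tV\int_Mr_-\,dv\le c$, then there is a packing $\nu$ with $\int|E|\,d\nu\ge V/2$, all of whose sets satisfy
$$0<|E|\le c^{-1}t^{m/2},\qquad\int_M(P_t\one_E)^2\,dv\ge c\,|E| .$$
\end{thm}

Finally, neither of our two exponents can be lowered.

\begin{thm}\label{sharp}
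\begin{enumerate}
\item If $0<p<m/2$, every closed $m$-manifold carries metrics of volume one with $\int r_-^p$ arbitrarily small.
\item If $0<p<1$ and $m\ge2$, there are closed $m$-manifolds of volume one with $\int|\Rm|^p\to0$ and $\lambda_1\to\infty$.
\end{enumerate}
\end{thm}

Section \ref{sec:proj} compares the volume of a map into the space of densities with the volumes of its projections. Section \ref{sec:fisher} estimates this volume and proves Theorems \ref{hyp} and \ref{simp}. Section \ref{sec:eig}, which can be read independently, proves Theorems \ref{eig} and \ref{pack}. The examples of Theorem \ref{sharp} occupy the last section.

\section{Volume of projections in the space of densities}\label{sec:proj}

In this section $M$ is oriented and $m\ge3$. Let $\tilde M$ be the universal cover and $\Gamma$ its deck group. By a \emph{kernel} we mean a smooth $\Gamma$-invariant function $\phi>0$ on $\tilde M\times\tilde M$ such that $\int\phi(x,y)\,dy=1$ and
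\begin{equation}\label{moments}
\sup_x\ \E\big[\,|\nabla^j\phi/\phi|^N\big]<\infty\qquad\text{for all }j,N .
\end{equation}
Here derivatives are taken in $x$, and $\E[\,\cdot\,]=\int(\,\cdot\,)\,\phi(x,y)\,dy$. Condition \eqref{moments} and Fubini's theorem justify all the differentiations under the integral below. Put
$$w=\log\phi,\qquad G=\E[dw\otimes dw],\qquad I=\tr G .$$
The tensor $G$ descends to $M$. It is the Fisher metric induced by the map $x\mapsto\phi(x,\cdot)$, and its volume density satisfies $\sqrt{\det G}\le(I/m)^{m/2}$.

The two lemmas below are versions of the barycenter inequality of \cite{BCG2} and of the smoothing inequality of \cite[\S2.4]{G1} (see also \cite{BCG1}). In the first we count preimages under a projection whose fibers are planes of codimension $m$. In the second we average over projections onto coordinate $m$-planes.

\begin{lemma}\label{bary}
If $f:M\to X$ is a map to a closed oriented hyperbolic $m$-manifold, then every kernel satisfies
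$$|\deg f|\Vol(X)\le(m-1)^{-m}\int_MI^{m/2}\,dv .$$
\end{lemma}

\begin{proof}
Let $\tilde f:\tilde M\to\bbH^m$ be a lift. Denote by $\nu_z$ the visual probability measure on $\partial\bbH^m$ seen from $z$, and by $b_\xi$ the Busemann function of $\xi\in\partial\bbH^m$. The measure $\mu_x=\E[\nu_{\tilde f(y)}]$ has no atoms. Hence $z\mapsto\int b_\xi(z)\,d\mu_x(\xi)$ is proper and strictly convex, and there is a unique point $F(x)$ with
\begin{equation}\label{bar}
\int (db_\xi)_{F(x)}\,d\mu_x(\xi)=0 .
\end{equation}
At $F(x)$ let $H=\int db_\xi\otimes db_\xi\,d\mu_x$, which is positive definite of trace one. Since $\nabla db_\xi=\Id-db_\xi\otimes db_\xi$, the implicit function theorem shows that $F$ is smooth. Being equivariant, it descends to a map homotopic to $f$.

Differentiating \eqref{bar} and using the Cauchy-Schwarz inequality, we get
$$|\langle(\Id-H)\,dF(u),u'\rangle|\le G(u,u)^{1/2}H(u',u')^{1/2}.$$
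By \cite[Appendix B]{BCG2}, a positive definite $m\times m$ matrix of trace one with $m\ge3$ satisfies $\det H/\det(\Id-H)^2\le m^m/(m-1)^{2m}$. Therefore
$$|\det dF|\le\frac{\sqrt{\det H}}{\det(\Id-H)}\sqrt{\det G}\le\frac{I^{m/2}}{(m-1)^m}.$$
Almost every point of $X$ has at least $|\deg f|$ preimages, and the area formula finishes the proof.
\end{proof}

\begin{lemma}\label{smooth}
Every kernel satisfies $\|M\|\le\sqrt{m!}\int_M(I/m)^{m/2}\,dv$.
\end{lemma}

\begin{proof}
By the duality and mapping theorems of \cite{G1}, $\|M\|$ is the supremum of $\langle c,[M]\rangle$ over the alternating homogeneous cocycles $c:\Gamma^{m+1}\to[-1,1]$. Let $D$ be a Borel fundamental domain and $\phi_\gamma(x)=\int_{\gamma D}\phi(x,y)\,dy$. Then $\langle c,[M]\rangle=\int_M\Omega$, where
$$\Omega=\sum c(\gamma_0,\dots,\gamma_m)\,\phi_{\gamma_0}\,d\phi_{\gamma_1}\wedge\dots\wedge d\phi_{\gamma_m}.$$
Indeed, this is Whitney's formula for locally finite equivariant partitions of unity, and $(\phi_\gamma)$ is a limit of such partitions as a $C^1$ map into $\ell^1(\Gamma)$. Let $y_1,\dots,y_m$ be independent with law $\phi(x,y)\,dy$. Then
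$$|\Omega|\le\E\,\big|dw(x,y_1)\wedge\dots\wedge dw(x,y_m)\big| .$$
Expanding the determinant shows that the mean square of this wedge product is $m!\det G$. Thus $|\Omega|\le\sqrt{m!\det G}$.
\end{proof}

\section{Estimating the Fisher metric: proofs of Theorem \ref{hyp} and Theorem \ref{simp}}\label{sec:fisher}

We apply Bochner's formula to kernels that are almost harmonic in $x$. For the Poisson kernel and a pointwise curvature bound, a computation of this kind was made by Wang \cite{W}. Here we keep it as an equation for the function $I$ on $M$, which we then test against a power of $I$.

\begin{prop}\label{fisher}
Let $m\ge4$. There is a sequence of kernels for which $\int_MI^{m/2}\,dv$ converges to a limit at most equal to $(m-1)^{m/2}\int_Mr_-^{m/2}\,dv$. If these two numbers are equal and positive, then $g$ is an Einstein metric of negative scalar curvature.
\end{prop}

\begin{proof}
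\emph{The kernels.} Let $q_t$ be the heat kernel of $\tilde M$. The Gaussian bounds of \cite{LY,CY} and interior parabolic estimates give, for each $\epsilon>0$ and with $d=d(x,y)$,
$$|\nabla^jq_1|\le C_{j,\epsilon}\,e^{-(1-\epsilon)d^2/4},\qquad q_1\ge C_\epsilon^{-1}e^{-(1+\epsilon)d^2/4}.$$
Since volume grows at most exponentially, $q_1$ is a kernel. Fix a probability density $\beta$ that is the square of a function in $C_c^\infty(0,1)$. Put $\beta_L(s)=L^{-1}\beta(s/L)$ and
$$\phi(x,y)=\int q_{1+s}(x,y)\beta_L(s)\,ds=\iint q_1(x,z)\,q_s(z,y)\,\beta_L(s)\,dz\,ds .$$
Note that $\Delta\phi=-\int q_{1+s}\beta_L'\,ds$. Regard $q_1(x,z)q_s(z,y)\beta_L(s)$ as a probability density in $(z,s,y)$. Then $\nabla^j\phi/\phi$ and $\nabla^j\Delta\phi/\phi$ are the conditional expectations, given $y$, of
$$\frac{\nabla^jq_1}{q_1}(x,z)\qquad\text{and}\qquad-\frac{\beta_L'}{\beta_L}(s)\,\frac{\nabla^jq_1}{q_1}(x,z).$$
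By Jensen's inequality, \eqref{moments} holds uniformly in $L$, and
\begin{equation}\label{almost}
\E\big[|\Delta\phi/\phi|^2+|\nabla\Delta\phi/\phi|^2\big]=O(L^{-2}).
\end{equation}

\emph{The equation for $I$.} Put $S=|\nabla w|^2$ and $\delta=\Delta\phi/\phi=\Delta w+S$, and define
\begin{gather*}
R=\nabla^2w+\frac{Sg-dw\otimes dw}{m-1},\qquad Q=\E|R|^2,\\
\sigma=\E(S-I)^2,\qquad J=\E[S\nabla w].
\end{gather*}
Bochner's formula and direct expansion give
\begin{align*}
\Delta I&=\E\big[2|\nabla^2w|^2+2\Ric(\nabla w,\nabla w)+2\langle\nabla w,\nabla\delta\rangle+\delta S\big],\\
|\nabla^2w|^2&=|R|^2+\frac{S^2+\langle\nabla w,\nabla S\rangle-2\delta S}{m-1},\\
\dv J&=\E\big[\langle\nabla w,\nabla S\rangle+\delta S\big].
\end{align*}
By \eqref{almost}, the expectations of the terms containing $\delta$ are $O(L^{-1})$. By \eqref{moments}, the tensors $G,I,Q,\sigma,J$ converge in $C^\infty(M)$ along a sequence $L\to\infty$. We keep the same letters for their limits, which satisfy
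\begin{equation}\label{main}
\tfrac12\Delta I=Q+\frac{I^2+\sigma+\dv J}{m-1}+\langle\Ric,G\rangle .
\end{equation}

Differentiating $\int\phi\,dy=1$ gives $\E[\nabla w]=0$ and $\E[\nabla^2w]=-G$. If $G^0$ is the trace-free part of $G$, we thus have, for each $L$,
$$J=\E[(S-I)\nabla w],\qquad\E[R]=-\tfrac m{m-1}G^0,\qquad\nabla I=2\,\E[R\nabla w]+J .$$
The Cauchy-Schwarz inequality yields the following bounds, which pass to the limit:
\begin{equation}\label{cs}
|J|^2\le\sigma I,\qquad\tfrac{m^2}{(m-1)^2}|G^0|^2\le Q,\qquad|\nabla I|\le\sqrt I\,(2\sqrt Q+\sqrt\sigma).
\end{equation}

\emph{Integration.} Let $p=m/2\ge2$ and $I_\epsilon=I+\epsilon$. Multiplying \eqref{main} by $I_\epsilon^{p-2}$ and integrating by parts, we obtain
\begin{multline*}
\int_MI_\epsilon^{p-2}\Big(Q+\frac{I^2+\sigma}{m-1}+\langle\Ric,G\rangle\Big)
=(p-2)\int_MI_\epsilon^{p-3}\Big(\frac{\langle\nabla I,J\rangle}{m-1}-\frac{|\nabla I|^2}2\Big)\\
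\le\frac{p-2}{2(m-1)^2}\int_MI_\epsilon^{p-3}|J|^2\le\frac1{2(m-1)}\int_MI_\epsilon^{p-2}\sigma .
\end{multline*}
Since $G\ge0$ and $|G|^2=I^2/m+|G^0|^2$, we also have
\begin{equation}\label{young}
\begin{split}
-\langle\Ric,G\rangle\le\langle\Ric^-,G\rangle&\le\frac{m-1}{2m}|\Ric^-|^2+\frac m{2(m-1)}|G|^2\\
&\le\frac{m-1}2r_-^2+\frac{I^2}{2(m-1)}+\frac Q2 .
\end{split}
\end{equation}
We insert this, let $\epsilon\to0$ and apply H\"older's inequality:
\begin{equation}\label{final}
\begin{split}
\int_MI^{p-2}\big(I^2+(m-1)Q+\sigma\big)&\le(m-1)^2\int_MI^{p-2}r_-^2\\
&\le(m-1)^2\|I\|_{L^p}^{p-2}\|r_-\|_{L^p}^2 .
\end{split}
\end{equation}
Hence $\|I\|_{L^p}\le(m-1)\|r_-\|_{L^p}$, which is the first assertion.

Suppose that these two norms are equal and positive. On the set $\{I>0\}$ we then have $Q=\sigma=0$ and equality in \eqref{young}. By \eqref{cs} and connectedness, $I$ is a positive constant and $G=(I/m)g$. Equality in \eqref{young} gives $\Ric^-=\frac m{m-1}G$, so that $\Ric=-\frac I{m-1}g$.
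\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp}]
The inequality follows from Lemma \ref{bary} and Proposition \ref{fisher}. If equality holds, the proposition allows us to rescale $g$ so that $\Ric=-(m-1)g$. Then $V=|\deg f|\Vol(X)$, and the rigidity theorem of \cite{BCG2} recalled in the introduction applies. The converse is immediate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simp}]
Combine Lemma \ref{smooth} with Proposition \ref{fisher}.
\end{proof}

\section{Proofs of Theorem \ref{eig} and Theorem \ref{pack}}\label{sec:eig}

When the curvature is only integrable, Bochner's formula is useful only for bounded vector fields. Lemma \ref{trunc} replaces the gradient of one real function by such a field. This leads to an approximate Li-Yau estimate for one solution of the heat equation, which we extend to covers by averaging over projections.

In this section, integrals written without a measure and the $L^2$ norm $\|\cdot\|$ refer to the probability measure $dv/V$. We put $K=\sqrt m\int r_-$ and note that $\Ric\ge-\sqrt m\,r_-\,g$. The letter $C$ denotes constants depending only on $m$. Vector fields are identified with 1-forms, and $\cQ(Y)=\|dY\|^2+\|\dv Y\|^2$ is the quadratic form of the Hodge Laplacian $\Delta_H\ge0$.

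\begin{lemma}\label{trunc}
Let $0<\varepsilon\le1$, and let $\kappa\ge0$ be smooth with $\Ric\ge-\kappa g$ and $\int\kappa\le\varepsilon^4$. If $u$ is smooth with $|u|\le1$ and $|\Delta u|\le1$, there is a smooth $1$-form $Y$ such that
$$|Y|\le1/\varepsilon,\qquad\|Y-du\|^2+\cQ(Y-du)\le C\varepsilon^2 .$$
\end{lemma}

\begin{proof}
Put $f=u-\Delta u$ and consider the capillarity equation
$$v-\dv Z=f,\qquad Z=\frac{\nabla v}W,\qquad W=\sqrt{1+\varepsilon^2|\nabla v|^2}.$$
We have $\nabla Z=a\nabla^2v$, where $a=W^{-1}(\Id-\varepsilon^2Z\otimes Z)$ has eigenvalue $W^{-3}$ along $Z$ and $W^{-1}$ on $Z^\perp$. The maximum principle gives $|v|\le2$. At a maximum of $|\nabla v|$, differentiating the equation along $\nabla v$ gives
$$|\nabla v|^2\le\langle\nabla f,\nabla v\rangle-\Ric(\nabla v,\nabla v)/W,$$
so $|\nabla v|\le\max|\nabla f|+\max\kappa/\varepsilon$. With these a priori bounds the equation is uniformly elliptic, and the continuity method provides a smooth solution. Setting $h=\dv Z$, we have
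$$|h|\le4,\qquad|Z|\le1/\varepsilon,\qquad\int|Z|^2\le-\int hv\le8 .$$

Let $A=a^{1/2}\,\nabla^2v\,a^{1/2}$. Then $\tr\big((\nabla Z)^2\big)=|A|^2$, a fact familiar from second order estimates for quasilinear equations (compare \cite{CM}). Hence
\begin{equation}\label{flux}
\dv(\nabla_ZZ-hZ)=|A|^2-h^2+\Ric(Z,Z).
\end{equation}
From $\nabla|Z|^2=2W^{-3}\nabla^2v\,Z$ we get
$$\langle\nabla|Z|^2,\nabla_ZZ\rangle\ge0,\qquad\langle\nabla|Z|^2,Z\rangle=2\langle AZ,Z\rangle .$$
Integrating \eqref{flux} against $|Z|^2$ therefore gives
$$\int|Z|^2|A|^2\le\int|Z|^2(h^2+2|h||A|)+\varepsilon^{-4}\int\kappa,$$
and so $\int|Z|^2|A|^2\le C$. It follows that
$$\int|Z|^4\le\int|Z|^2\langle Z,\nabla v\rangle=-\int v\,\big(h|Z|^2+2\langle AZ,Z\rangle\big)\le C .$$

Let $\chi\in[0,1]$ be a fixed smooth function of $W$, equal to $1$ for $W\le2$ and to $0$ for $W\ge3$. Since $\varepsilon^2|Z|^2=1-W^{-2}$ and $\nabla W=\varepsilon^2\nabla^2v\,Z$,
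$$|1-\chi|+|1-\chi W|\le C\varepsilon|Z|,\qquad|\nabla\chi|+|\nabla(\chi/W)|\le C\varepsilon^2|Z||A| .$$
Thus $\tilde v=\chi v$ satisfies $\|\tilde v-v\|+\|\nabla\tilde v-Z\|\le C\varepsilon$. Testing the equation $v-u=\dv(Z-\nabla u)$ against $\tilde v-u$, we find
$$\|v-u\|^2+\|Z-\nabla u\|^2\le\|\tilde v-v\|^2+\|\nabla\tilde v-Z\|^2\le C\varepsilon^2 .$$
Take $Y=\chi Z$. By the estimates above, $Y-Z$ and the two expressions
$$dY=d(\chi/W)\wedge dv,\qquad\dv Y-\Delta u=(v-u)+(\chi-1)h+\langle\nabla\chi,Z\rangle$$
all have norm at most $C\varepsilon$.
\end{proof}

\begin{prop}\label{scalar}
There is $N=N(m)$ with the following property. Let $0<\theta\le1/8$, $0<\theta t\le s\le t$ and $Kt\le\theta^N$, and put $\beta=(s/t)^{m/2}$. For every measurable $f:M\to[0,1]$ and every $\ell>0$,
$$\int\min(P_tf,\beta\ell)\le\int\min(P_sf,\ell)+\theta .$$
\end{prop}

\begin{proof}
We may assume that $f$ is smooth. Rescale the metric so that $s=\theta^{-2}$. Then $t\le\theta^{-3}$ and $K\le\theta^N$. Let
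$$u_0=\theta^2+(1-\theta^2)(1-\Delta)^{-1}f,\qquad u(\tau)=P_\tau u_0 .$$
We have $\theta^2\le u\le1$ and $|\Delta u|\le1$. The spectral theorem gives $\|u(\tau)-P_\tau f\|\le2\theta^2$ for $\tau\ge s$. So it suffices to prove the inequality for $u$ with error $\theta/2$.

Put $\varepsilon^4=2\theta^N$ and choose a smooth $\kappa\ge\sqrt m\,r_-$ with $\int\kappa\le\varepsilon^4$. For each $\tau$, let $Y_\tau$ be the form given by Lemma \ref{trunc} for $u(\tau)$. Define $\omega$ and $\zeta$ by
$$\partial_\tau\omega=-(\Delta_H+\kappa)\omega,\qquad\omega(0)=Y_0,\qquad\zeta=du-\omega .$$
Then $\|du\|+\|\omega\|\le C$. The quantities $\cQ(du_0)$ and $\cQ(Y_0)+\int\kappa|Y_0|^2$ are bounded, so the energy identities of the two flows give $\int_0^\infty\|\partial_\tau\zeta\|^2d\tau\le C$.

At a fixed time write $D=du-Y_\tau$, so that $\zeta=(Y_\tau-\omega)+D$. Using the equation $\partial_\tau\zeta+\Delta_H\zeta=\kappa\omega$ twice, we obtain
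\begin{align*}
\tfrac12\partial_\tau\|\zeta\|^2+\cQ(\zeta)&=\int\kappa\langle\omega,Y_\tau-\omega\rangle+\int\langle\partial_\tau\zeta,D\rangle+\cQ(\zeta,D)\\
&\le C\varepsilon^2+C\varepsilon\|\partial_\tau\zeta\|+\cQ(\zeta).
\end{align*}
Hence $\|\zeta(\tau)\|^2\le C\varepsilon(1+\tau)$. Call a quantity \emph{negligible} if it is at most $\theta^{-C}\sqrt\varepsilon$, with $C$ independent of $N$. Thus $\|\zeta\|$ is negligible on $[0,t]$.

We now follow the computation of Li and Yau \cite{LY}, with $\omega$ in place of $du$. Put $\xi=\omega/u$. Since $\Ric+\kappa g\ge0$, the Weitzenb\"ock formula gives
$$(\partial_\tau-\Delta)\frac{|\omega|^2}u\le-2u|\nabla\xi|^2\le-\frac2mu(\dv\xi)^2\le\frac2\tau u\dv\xi+\frac m{2\tau^2}u .$$
Moreover $u\dv\xi=\Delta u-|\omega|^2/u-\dv\zeta-\langle\xi,\zeta\rangle$. Consequently the function $U=\tau^2(|\omega|^2/u-\Delta u)-\frac m2\tau u$ satisfies
$$(\partial_\tau-\Delta)U\le-2\tau\big(\dv\zeta+\langle\xi,\zeta\rangle\big),\qquad U(0)=0 .$$
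We have $\|P_\rho\dv\zeta\|\le\rho^{-1/2}\|\zeta\|$ and $\int|\langle\xi,\zeta\rangle|\le C\theta^{-2}\|\zeta\|$. By Duhamel's formula, $\int U_+$ is negligible on $[0,t]$. So is $\int\big||du|^2-|\omega|^2\big|$. Therefore $\int\Lambda_+$ is negligible on $[s,t]$, where
$$\Lambda=\frac{|du|^2}u-\Delta u-\frac m{2\tau}u .$$

For a smooth function $\psi$ with $-1\le\psi'\le0$, an integration by parts gives
$$\frac d{d\tau}\int u\,\psi\big(\log(\tau^{m/2}u)\big)=-\int\psi'\Lambda\le\int\Lambda_+ .$$
Integrate from $s$ to $t$ and let $\psi(z)$ tend to $\min(1,\ell s^{m/2}e^{-z})$. This gives the required inequality for $u$ with a negligible error, which is at most $\theta/2$ when $N$ is large enough.
\end{proof}

A cover is a map $x\mapsto(\one_E(x))_E$ from $M$ to the probability densities in $L^1(\nu)$. We project it onto a line by adding up randomly chosen coordinates. The multiplicity bound controls the overlaps, so the number of sets does not enter the estimate.

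\begin{prop}\label{family}
Let $N'=(m+4)N$. Let $\theta,s,t,\beta$ be as in Proposition \ref{scalar}, with $Kt\le\theta^{N'}$. For every cover $\nu$ and every measurable choice of levels $\ell_E\in\{0\}\cup[\theta,\infty)$,
$$\iint\min(P_t\one_E,\beta\ell_E)\,d\nu\le\iint\min(P_s\one_E,\ell_E)\,d\nu+\theta .$$
\end{prop}

\begin{proof}
A set with $\ell_E=0$ or $\ell_E>1$ contributes no more to the left side than to the right side, so we discard such sets. Put $f_E=\theta\one_E/\ell_E$ and $d\nu'=(\ell_E/\theta)\,d\nu$. Then $f_E\le1$ and $\int f_E\,d\nu'\le1$. The two double integrals become
$$a_t=\iint\min(P_tf_E,\beta\theta)\,d\nu',\qquad a_s=\iint\min(P_sf_E,\theta)\,d\nu' .$$

Let $(E_i)$ be a Poisson process of intensity $\gamma\nu'$, where $\gamma=\frac12\theta^{2+m/2}$. Put $S=\sum f_{E_i}$ and $f=\min(S,1)$. For numbers $x_i\ge0$ and $l>0$, the Bonferroni inequality gives
\begin{equation}\label{bonf}
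\sum_i\min(x_i,l)-\frac1l\sum_{i<j}x_ix_j\le\min\Big(\sum_ix_i,l\Big)\le\sum_i\min(x_i,l).
\end{equation}
If $x_i=P_\tau f_{E_i}(x)$ with $\tau\ge0$, the expectation of $\sum_{i<j}x_ix_j$ is at most $\gamma^2/2$. In particular $\E(S-f)\le\gamma^2/2$.

Apply Proposition \ref{scalar} to $f$ with the parameter $\gamma\theta/2\in[\theta^{m+4},\theta]$, and use \eqref{bonf} on both sides:
\begin{align*}
\gamma a_t&\le\E\int\min(P_tf,\beta\theta)+\frac{\gamma^2}{\beta\theta}\\
&\le\E\int\min(P_sf,\theta)+\frac{\gamma\theta}2+\frac{\gamma^2}{\beta\theta}\le\gamma a_s+\gamma\theta .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{pack}]
We pass from small scales to large ones by diffusing each set and taking its level sets, as in the evolving set process of Morris and Peres \cite{MP}. For a cover $\nu$ put
\begin{align*}
a(\nu,s,\ell)&=\iint\min(P_s\one_E,\ell)\,d\nu,\\
b(\nu,s,\ell)&=\iint\min(P_s\one_E,\ell|E|)\,d\nu .
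\end{align*}
Both lie in $[0,1]$. They are nondecreasing and concave in $\ell$, and nondecreasing in $s$ by Jensen's inequality.

Let $L=5m+2$ and $N''=LN'+1$. Fix $c_0>0$ such that
\begin{equation}\label{c0}
\int_{\R^m}\min\big((4\pi)^{-m/2}e^{-|z|^2/4},c_0\big)\,dz<\tfrac18 .
\end{equation}
Fix $\theta_0\le2^{-N''}$ so small that $(m+15)\theta_0\le1/8$, and that $\theta\log(1+\theta^{-L})\le2$ for all $\theta\le\theta_0$. Assume $Kt\le\theta_0^{N''}$ and set
$$\theta_j=2^{-j}\theta_0,\qquad t_j=2^{-jN''}t,\qquad\eta_j=\theta_j^L .$$
For $j\ge1$ we have $t_{j-1}\le t_j/\theta_j$ and $Kt_{j-1}\le\eta_j^{N'}$. So Proposition \ref{family} applies with parameter $\eta_j$, final time $t_{j-1}$, and any initial time in $[\theta_j^4t_j,t_j]$.

By descending induction we construct covers $\nu_j$ for which the numbers $a_j=a(\nu_j,t_j,\eta_j)$ and $b_j=b(\nu_j,t_j,c_0t_j^{-m/2})$ satisfy
\begin{equation}\label{ind}
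a_{j-1}\le7\theta_{j-1},\qquad b_{j-1}\le b_j+(m+15)\theta_j .
\end{equation}

\emph{The new cover.} Suppose that $\nu_j$ is given with $a_j\le7\theta_j$, and write $\theta=\theta_j$, $\eta=\eta_j$. Put $f=P_\tau\one_E$ and $u=\sqrt{f+\eta}$. The nonnegative quantity $\int(f+\eta)\log(1+f/\eta)$ has derivative $-4\|\nabla u\|^2$ in $\tau$, and its initial value is at most $2\log(1+1/\eta)|E|/V$. We can therefore fix $\tau\in(0,\theta t_j]$ with
\begin{equation}\label{energy}
\int\|\nabla u\|^2\,d\nu_j\le\frac1{\theta^2t_j}.
\end{equation}
Let $\nu_{j-1}$ be the family of sets $E'=\{f>\lambda\}$, $0<\lambda<1$, with the measure $d\lambda\,d\nu_j$. It is a cover, because $\int f\,d\nu_j=1$.

\emph{The estimate of $a_{j-1}$.} Let $s=\theta^4t_j$, and let $q_s$ now be the heat kernel of $M$. Integrating the inequality $\min(P_s\one_{E'},\theta)\le\theta\one_{E'}+\one_{M\setminus E'}P_s\one_{E'}$ gives
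$$a(\nu_{j-1},s,\theta)\le\theta+\frac1V\iiint q_s(x,y)\,(f(y)-f(x))_+\,dx\,dy\,d\nu_j .$$
Distinguishing the cases $f(y)\le\eta$ and $f(y)>\eta$, we see that
$$(f(y)-f(x))_+\le\min(f(y),\eta)+3\sqrt{f(y)}\,|u(y)-u(x)| .$$
Also $\frac1V\iint q_s(x,y)(u(x)-u(y))^2\,dx\,dy\le2s\|\nabla u\|^2$. By the Cauchy-Schwarz inequality and \eqref{energy},
$$a(\nu_{j-1},s,\theta)\le\theta+a_j+3\sqrt2\,\theta\le13\theta .$$
Since $\theta(s/t_{j-1})^{m/2}\ge\theta^{L/2}\ge\eta_{j-1}$, Proposition \ref{family} gives $a_{j-1}\le14\theta=7\theta_{j-1}$.

\emph{The estimate of $b_{j-1}$.} Let $\ell=c_0t_j^{-m/2}$. We have $\int P_{t_j-\tau}\one_{E'}\,d\lambda=P_{t_j}\one_E$ and $\int|E'|\,d\lambda=|E|$. The integral of a minimum is at most the minimum of the integrals, so $b(\nu_{j-1},t_j-\tau,\ell)\le b_j$.

Apply Proposition \ref{family} from time $t_j-\tau$ to time $t_{j-1}$. Use the level $\ell|E'|$ when this number is at least $\eta_{j-1}$, and the level $0$ otherwise. At the final time, the sets of the second kind contribute at most $a_{j-1}$. Hence
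$$b\big(\nu_{j-1},t_{j-1},(1-\theta)^{m/2}c_0t_{j-1}^{-m/2}\big)\le b_j+15\theta .$$
By concavity in the level, the left side is at least $b_{j-1}-m\theta$. This proves \eqref{ind}.

\emph{The first step.} For a large index $J$, depending on $(M,g)$, we run the same step starting from point masses. That is, we replace $\one_E$, $|E|$, $d\nu_J$ and $\eta$ by $\delta_y$, $1$, $dy$ and $0$. We take $\tau=\theta_Jt_J$, so that $f=q_\tau(\cdot,y)$, and let $\lambda$ range over $(0,\max q_\tau)$. The role of $a_J$ is played by $0$. The Li-Yau inequality \cite{LY} gives $\int_M|\nabla f|^2/f\,dv\le2m/\tau+C(M,g)$, which implies \eqref{energy} for large $J$. The short time asymptotics of the heat kernel and \eqref{c0} give
$$b_J=\frac1V\iint\min\big(q_{t_J}(x,y),c_0t_J^{-m/2}\big)\,dx\,dy\le\frac18$$
for large $J$. Nothing else about $\nu_J$ was used.

\emph{Conclusion.} We arrive at a cover $\nu_0$ with $a_0\le1/8$ and $b_0\le1/4$. Give the sets the probability measure $V^{-1}|E|\,d\nu_0$. The bound on $b_0$ shows that $|E|>t^{m/2}/c_0$ has probability at most $1/4$. The bound on $a_0$ shows that $\int_M\min(P_t\one_E,\eta_0)\,dv>|E|/2$ has probability at most $1/4$. Remove these sets and the null sets. What remains is a packing with $\int|E|\,d\nu\ge V/2$, and its sets satisfy
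$$\int_M(P_t\one_E)^2\,dv\ge\eta_0\int_M(P_t\one_E-\eta_0)_+\,dv\ge\eta_0|E|/2 .$$
The theorem follows with $c=\min(c_0,\eta_0/2,\theta_0^{N''}/\sqrt m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eig}]
Choose $c'\le c$ with $(c')^{m/2}\le c^2/4$, and apply Theorem \ref{pack} with
$$t=c'\left(\frac1V\int_Mr_-\,dv+\Big(\frac kV\Big)^{2/m}\right)^{-1}.$$
The total mass $n$ of $\nu$ satisfies $n\ge cV/(2t^{m/2})\ge2k/c$.

We average over the test functions $\one_E/\sqrt{|E|}$, in the manner of Kr\"oger \cite{Kr}. Let $(\varphi_i)$ be an orthonormal eigenbasis of $L^2(M,dv)$. The multiplicity bound gives
$$\int\frac1{|E|}\Big(\int_E\varphi_i\,dv\Big)^2d\nu\le\int\!\!\int_E\varphi_i^2\,dv\,d\nu\le1 .$$
Separating the indices $i<k$ from the others, we obtain
$$cn\le\int\frac1{|E|}\int_M(P_t\one_E)^2\,dv\,d\nu\le k+e^{-2t\lambda_k}n .$$
Thus $e^{-2t\lambda_k}\ge c/2$, which is the first estimate of the theorem. The second follows from H\"older's inequality.
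\end{proof}

\section{Metrics of unit volume and small curvature integral}

\begin{proof}[Proof of Theorem \ref{sharp}]
For (1), fix a metric on $M$ minus a point which, outside a compact set, is isometric to the complement of a ball in $\R^m$. Cut it at a large radius and close it with a rotationally symmetric cap of nonnegative curvature. The volume $V$ tends to infinity with the radius, while $\int r_-^p\,dv$ stays fixed. Rescaling to volume one multiplies this integral by $V^{2p/m-1}$, which tends to $0$.

For (2), take closed hyperbolic surfaces $S_j$ whose areas tend to infinity and whose first eigenvalues stay bounded away from zero \cite{BBD}. Flattening the triangles of a sufficiently fine triangulation with angles bounded below gives a flat cone metric which is $2$-bi-Lipschitz to $S_j$.

Near a vertex this metric is $d\rho^2+\alpha^2\rho^2d\vartheta^2$, with $1/4\le\alpha\le4$. Replace it by $d\rho^2+\delta^2h(\rho/\delta)^2d\vartheta^2$. Here $h$ is smooth, equals $\rho$ near $0$, equals $\alpha\rho$ for $\rho\ge1$, and lies between these two functions. The bi-Lipschitz constants are uniform, so the first eigenvalues remain bounded away from zero, independently of $j$ and $\delta$. For fixed $j$, the integral of $|\Rm|^p$ is $O(\delta^{2-2p})$.

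Now take the product with the flat torus $\R^{m-2}/\mathbb Z^{m-2}$ and rescale to volume one. Then $\lambda_1\to\infty$ as $j\to\infty$. Choosing $\delta$ small enough for each $j$ makes $\int|\Rm|^p$ tend to $0$.
\end{proof}

\end{document}
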